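\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Recovery of a Lorentzian metric from second harmonic generation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a wave equation with a quadratic nonlinearity on a globally hyperbolic spacetime of dimension at least four, with unknown time-dependent coefficients. We show that the first two Taylor coefficients of the source-to-solution map determine the metric, the lower order terms and the coefficient of nonlinearity, up to gauge, near a light ray joining the sources to the receivers. The source and receiver sets can be arbitrarily small, and the ray can pass through caustics. Earlier nonlinear methods for recovering the metric need the interaction of at least three waves. The order two is optimal, and our one condition on the ray, which holds for generic metrics, cannot be dropped. The proof uses the second harmonic of a single Gaussian beam to obtain a Jacobi weighted ray transform, and shows that this transform determines its own weight. We also prove that the transform is injective in every dimension.
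\end{abstract}

\section{Introduction}

A weak wave crossing a medium with a quadratic nonlinearity generates a second wave at twice its frequency. This second harmonic is the strongest nonlinear signal, and it is the one commonly recorded in ultrasound and optical imaging. Each further order of interaction is smaller by another factor of the amplitude. Nevertheless, the mathematical results that use a nonlinearity to find an unknown time-dependent geometry all rest on these weaker signals.

The goal of this paper is to decide whether the second order response already determines the geometry. Let $(M,g)$ be a smooth, time-oriented, globally hyperbolic Lorentzian manifold of dimension $n\ge4$ and signature $(-,+,\dots,+)$. Our model is
\begin{equation}\label{eq}
Pu+N(x,u)=f,\qquad u=0\ \text{ outside }J^+(\supp f),
\end{equation}
where
\[
Pu=\Box_gu+b(\nabla u)+qu,\qquad N(x,u)=a(x)u^2+O(u^3).
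\]
Here $\Box_g=\operatorname{div}\nabla$, $b$ is a one-form, and all coefficients are real and smooth.

Sources are placed in an open set $U\subset M$, and waves are recorded in an open set $V\subset M$. For $f\in C_c^\infty(U)$, let $u_\varepsilon$ be the small solution with source $\varepsilon f$. The data are the \emph{linear} and \emph{quadratic responses}
\[
\Lambda'f=\partial_\varepsilon u_\varepsilon|_{\varepsilon=0}\big|_V,\qquad
\Lambda''f=\tfrac12\partial_\varepsilon^2u_\varepsilon|_{\varepsilon=0}\big|_V .
\]
They have a gauge invariance. If two equations are related by a diffeomorphism $\Psi$ and positive functions $\alpha,\beta$ through
\begin{equation}\label{gauge}
\Psi^*P_2=\alpha\circ P_1\circ\beta,\qquad \Psi^*a_2=\alpha\beta^2a_1,
\end{equation}
then their responses agree, provided $\Psi$ fixes $U\cup V$ pointwise, $\alpha=1$ on $U$ and $\beta=1$ on $V$. The first identity includes $\Psi^*g_2=(\alpha\beta)^{-1}g_1$.

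Kurylev, Lassas and Uhlmann \cite{KLU} recovered the conformal class of $g$ for $\Box_gu+au^2=f$ in dimension four from the \emph{fourth} order response; see \cite{LUW,HUZ} for extensions. Interactions of \emph{three} waves were introduced in \cite{CLOP}. Feizmohammadi, Lassas and Oksanen \cite{FLO} used them to recover the metric for $\Box_gu+u^m=f$, $m\ge3$, with disjoint sources and receivers. The recent recovery of lower order and nonlinear terms in \cite{CLZ}, for a fixed metric without null cut points, also uses three or more waves. As noted in \cite{FLO}, two interacting waves create no singularities travelling in new directions, so these methods do not reach order two. Order one is the Lorentzian Calder\'on problem; see \cite{ORS} for uniqueness under additional hypotheses and \cite{OS} for counterexamples.

We start from an idea that Acosta, Uhlmann and Zhai \cite{AUZ} used for the Westervelt equation with a \emph{known} sound speed. The second order interaction of Gaussian beams on one and the same ray gives the Jacobi weighted ray transform of the coefficient of nonlinearity. This transform was introduced by Feizmohammadi and Oksanen \cite{FO1}. They inverted it along a single geodesic without conjugate points in a manifold of dimension two or three, and left higher dimensions open. In our problem the weight is unknown as well, and we show that the transform determines it.

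Call two distinct points of a null geodesic a \emph{perfect focus} if they are conjugate with the largest possible multiplicity, $n-2$. We topologize compact null geodesic segments by their initial vector and parameter length, and use the following condition on a segment $\gamma$.
\begin{itemize}
\item[(F)] The segments without a perfect focus are dense in a neighborhood of $\gamma$.
\end{itemize}
Our main result is as follows.

\begin{theorem}\label{main}
Consider two equations \eqref{eq} on manifolds $M_1,M_2$ of dimension $n\ge4$ that share the open set $U\cup V$. Assume that the time orientations and the coefficients $g,b,q,a$ agree on $U$, and that
\[
\Lambda_1'=\Lambda_2',\qquad\Lambda_1''=\Lambda_2''.
\]
Let $\gamma_1$ be a future-directed null geodesic segment in $M_1$ from $x_-\in U$ to $x_+\in V$. Then the null geodesic of $M_2$ with the same initial vector also reaches $x_+$. Denote this segment by $\gamma_2$.

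Suppose that, for $j=1,2$, $\gamma_j$ satisfies \textup{(F)} and $a_j$ has no zeros on $\gamma_j$. Then there are neighborhoods $W_j$ of $\gamma_j$, a diffeomorphism $\Psi:W_1\to W_2$ taking $\gamma_1$ to $\gamma_2$, and positive $\alpha,\beta\in C^\infty(W_1)$ such that \eqref{gauge} holds. Moreover $\Psi$ is the identity near $x_\pm$, $\alpha=\beta=1$ near $x_-$, and $\beta=1$ near $x_+$.
\end{theorem}

Nothing is assumed about the coefficients on $V$. If $b_j=0$, $a_j=1$ and $n\ne6$, comparing first order terms in \eqref{gauge} gives $(n-6)\,d\beta=0$. In that case $\Psi$ is an isometry and $\Psi^*q_2=q_1$, on a connected neighborhood of $\gamma_1$.

\begin{corollary}\label{global}
Let the two equations be as in the first paragraph of Theorem \ref{main}. Assume that $a_1,a_2$ have no zeros and that all null geodesic segments in $M_1,M_2$ satisfy \textup{(F)}. Let $D_j$ be the set of $x\in M_j$ such that every null geodesic through $x$ meets $U$ before $x$ and $V$ after $x$. Then \eqref{gauge} holds for a diffeomorphism $\Psi:D_1\to D_2$ that is the identity on $D_1\cap(U\cup V)$.
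\end{corollary}

Condition (F) holds whenever $\gamma$ itself has no perfect focus. It allows cut points and conjugate points, and for a generic metric it holds for all segments (Proposition \ref{generic}). Once a ray has passed a cut point, small neighborhoods of its two ends are chronologically related. This configuration is excluded in \cite{FLO} and covered here. On the other hand, \cite{FLO} recovers a whole causal diamond, while we recover a neighborhood of the rays from $U$ to $V$.

Sections \ref{S2} and \ref{S3} treat the forward problem and its second order linearization. Section \ref{S4} contains the proofs of the main results. They rely on Theorem \ref{jacobi}, which also settles the case left open in \cite{FO1}. In Section \ref{S5} we prove that (F) is generic, and show that neither $\Lambda''$ nor (F) can be omitted from Theorem \ref{main}. Section \ref{S6} concludes.

\section{Well-posedness for small sources}\label{S2}

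We recall some consequences of global hyperbolicity. For compact $K,K'$, the sets $J^\pm(K)$ are closed and $J^+(K)\cap J^-(K')$ is compact. Null geodesics are injective, and a future-inextendible one eventually leaves $J^-(K)$ and does not return.

For smooth $f$ with past compact support, there is a unique smooth $Gf$ with past compact support such that $PGf=f$. It satisfies $\supp Gf\subset J^+(\supp f)$. The operator $G$ is continuous from $C_c^\infty$ to $C^\infty$ \cite{BGP,Bar}, and from $H^s_{\rm comp}$ to $H^{s+1}_{\rm loc}$ by energy estimates.

Fix $f\in C_c^\infty(U)$, a compact set $K\subset V$, and $\chi\in C_c^\infty(M)$ equal to one near $J^+(\supp f)\cap J^-(K)$. For $s>n/2$, apply the implicit function theorem to
\[
u=G\big(\varepsilon f-\chi N(x,u)\big)
\]
in $H^s$ of a relatively compact neighborhood of $\supp\chi$. For small $\varepsilon$ this gives a unique small solution $u_\varepsilon$, depending smoothly on $\varepsilon$. It solves \eqref{eq} with source $\varepsilon f$ near $J^-(K)$. By finite speed of propagation, its restriction to $K$ does not depend on $\chi$.

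\section{Second order linearization}\label{S3}

Differentiating in $\varepsilon$ gives $u_\varepsilon=\varepsilon u+\varepsilon^2v+O(\varepsilon^3)$, where $Pu=f$ and $Pv=-au^2$. Therefore
\begin{equation}\label{resp}
\Lambda'f=(Gf)|_V,\qquad \Lambda''f=-G\big(a(Gf)^2\big)\big|_V .
\end{equation}
By linearity and polarization, the responses to real sources determine the right sides of \eqref{resp} for complex sources. We use complex sources from now on. Only \eqref{resp} enters the proofs below.

\section{Proof of the main theorem}\label{S4}

\subsection{Jacobi fields}

Put $d=n-2$. Along a null geodesic $\gamma$, choose a parallel orthonormal frame of the \emph{screen} $\dot\gamma^\perp/\R\dot\gamma$. Jacobi fields orthogonal to $\dot\gamma$ project to solutions of
\begin{equation}\label{jac}
\ddot y+R(t)y=0,\qquad y(t)\in\R^d,
\end{equation}
where $R$ is a symmetric matrix of curvature components. Write $y(t)=A(t)y(0)+B(t)\dot y(0)$. The flow of \eqref{jac} is symplectic, so $\Phi=(A,B)$ satisfies
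\begin{equation}\label{frame}
\Phi(0)=(I,0),\qquad AB^T=BA^T,\qquad \dot BA^T-\dot AB^T>0 .
\end{equation}
We call any smooth family of real $d\times2d$ matrices on $[0,T]$ satisfying \eqref{frame} a \emph{Jacobi frame}, and we set $L(t)=\ker\Phi(t)\subset\R^{2d}$. This is the Jacobi curve, in the terminology of \cite{AZ}. For \eqref{jac}, a perfect focus is a pair $t\ne t'$ with $L(t)=L(t')$.

Let $\Sg$ be the set of complex symmetric $d\times d$ matrices with positive definite imaginary part, and put $Y(t,H)=A(t)+B(t)H$.

\begin{lemma}\label{basic}
For a Jacobi frame the following hold.
\begin{enumerate}
\item[(i)] $L(t)$ is Lagrangian, and $Y(t,H)$ is invertible for $H\in\Sg$.
\item[(ii)] $\det B$ has finitely many zeros. For small $t$, $Q=A^{-1}B$ is symmetric and $\dot Q>0$.
\item[(iii)] The function $H\mapsto\det Y(t,H)$, known up to a constant factor, determines $L(t)$.
\end{enumerate}
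\end{lemma}

\begin{proof}
By \eqref{frame}, $\Phi$ has rank $d$, and its kernel is spanned by the columns of $(-B,A)^T$, which are mutually symplectically orthogonal. Thus $L(t)$ is Lagrangian. Since it is real,
\begin{equation}\label{iso}
\Im(\bar c_1^{\,T}c_2)=0\quad\text{for }(c_1,c_2)\in L(t)\otimes\C .
\end{equation}
If $Yc=0$, apply this to $(c,Hc)$ to get $c=0$. This proves (i).

Suppose that $c_k^TB(t_k)=0$, with unit vectors $c_k\to c$ and $t_k\to t$, $t_k\neq t$. Then $B(t)^Tc=0$, so $B(t)A(t)^Tc=0$. Hence $c_k^T(B(t_k)-B(t))A(t)^Tc=0$. Dividing by $t_k-t$ and passing to the limit gives $c^T(\dot BA^T-\dot AB^T)c=0$, a contradiction. The rest of (ii) follows from \eqref{frame} and $\dot Q=A^{-1}(\dot BA^T-\dot AB^T)A^{-T}$.

The matrix $BY^T$ is symmetric, hence so is $Z=Y^{-1}B$. The derivative of $\log\det Y$ in a symmetric direction $K$ is $\tr(ZK)$, so it determines $Z$. Finally, $Y^{-1}\Phi=(I-ZH,Z)$ has kernel $L(t)\otimes\C$.
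\end{proof}

Let $m(t,H)=(\det Y(t,H))^{-1/2}$, with the continuous branch equal to $1$ at $t=0$. The \emph{Jacobi weighted ray transform} of a function $w$ is
\[
\mathscr Jw(H)=\int_0^Tw(t)\,m(t,H)\,dt,\qquad H\in\Sg .
\]

We will need to move the initial point. Suppose that two Jacobi frames satisfy $L_1(t_1)=L_2(t_2)$. Choose a real symplectic matrix $\mathcal S$ mapping $\{0\}\times\R^d$ onto this subspace. Then $\Phi_j(t_j)\mathcal S=(C_j,0)$ with $C_j$ invertible, and the \emph{restarted} frames
\[
\hat\Phi_j(t)=C_j^{-1}\Phi_j(t_j+t)\mathcal S
\]
satisfy \eqref{frame}. Write $\mathcal S^{-1}\binom IH=\binom I{\hat H}K$ with $K$ invertible. The map $H\mapsto\hat H$ is the usual action of the symplectic group on $\Sg$. It is a bijection, independent of $j$, and taking determinants gives
\begin{equation}\label{restart}
m_j(t_j+t,H)=m_j(t_j,H)\,\hat m_j(t,\hat H).
\end{equation}
If $L_j$ is injective, then $\hat B_j(t)\ne0$ for all $t>0$.

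\subsection{Construction of Gaussian beam solutions}

Let $\gamma$ be a future-directed null geodesic. A \emph{Gaussian phase} along a compact piece of $\gamma$ is a smooth complex function $\varphi$, defined near that piece, such that
\begin{itemize}
\item $\varphi=0$ and $\nabla\varphi=\dot\gamma$ on $\gamma$;
\item $\Im\varphi\ge c\operatorname{dist}(\cdot,\gamma)^2$ for some $c>0$, in an auxiliary Riemannian distance;
\item $g(\nabla\varphi,\nabla\varphi)$ vanishes to infinite order on $\gamma$.
\end{itemize}
Its transport operator is $\mathcal T=2g(\nabla\varphi,\nabla\,\cdot\,)+\Box_g\varphi+b(\nabla\varphi)$.

We use three standard facts \cite{Ral,FO2}. For every $H\in\Sg$ there is a Gaussian phase whose Hessian at $\gamma(0)$ induces $H$ on the screen. The Taylor series along $\gamma$ of a Gaussian phase extends uniquely to any longer piece. An equation $\mathcal Tw=k$, with $k$ vanishing near the initial point, can be solved to infinite order on $\gamma$ by a function vanishing near that point, and the Taylor series of $w$ is unique. In each case the Taylor coefficients solve ordinary differential equations along $\gamma$.

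Differentiating the eikonal equation once and twice shows that, on $\gamma$, the Hessian endomorphism $\mathcal H$ of $\varphi$ satisfies
\[
\mathcal H\dot\gamma=0,\qquad\nabla_{\dot\gamma}\mathcal H+\mathcal H^2+\operatorname{Riem}(\cdot,\dot\gamma)\dot\gamma=0 .
\]
By symmetry its range lies in $\dot\gamma^\perp$. Hence it induces an endomorphism of the screen with the same trace, and by the Riccati equation this endomorphism is $\dot YY^{-1}$. So $\Box_g\varphi=\frac d{dt}\log\det Y$ on $\gamma$. Consequently
\begin{equation}\label{transport}
\mathcal T(Ec)=2E\dot c\ \text{ on }\gamma,\qquad
E(t,H)=m(t,H)\exp\Big(-\frac12\int_0^tb(\dot\gamma)\Big).
\end{equation}

Now assume $\gamma([-\epsilon,0])\subset U$. Take a smooth function $\chi(t)$ that equals $0$ for $t\le-2\epsilon/3$ and $1$ for $t\ge-\epsilon/3$. Take $h\in C_c^\infty(U)$, supported close to $\gamma([-2\epsilon/3,-\epsilon/3])$, with $h=2E\dot\chi$ on $\gamma$. We use the source
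\[
f_\lambda=i\lambda he^{i\lambda\varphi},\qquad \lambda\to+\infty,
\]
and put $u_\lambda=Gf_\lambda$, $v_\lambda=-G(au_\lambda^2)$. The formal series
\begin{equation}\label{series}
e^{i\lambda\varphi}\sum_{k\ge0}\lambda^{-k}\fu_k,\qquad e^{2i\lambda\varphi}\sum_{k\ge0}\lambda^{-1-k}\fv_k
\end{equation}
solve the equations for $u_\lambda$ and $v_\lambda$ if, to infinite order on $\gamma$,
\begin{equation}\label{hier}
\begin{gathered}
\mathcal T\fu_0=h,\qquad i\mathcal T\fu_k+P\fu_{k-1}=0\quad(k\ge1),\\
2i\mathcal T\fv_k+P\fv_{k-1}=-a\sum_{l=0}^k\fu_l\fu_{k-l}\quad(k\ge0,\ \fv_{-1}=0).
\end{gathered}
\end{equation}
We take the solutions that vanish near $\gamma(-\epsilon)$. By \eqref{transport}, on $\gamma$,
\begin{equation}\label{lead}
\fu_0=\chi E,\qquad\fv_0=Ec_0,\qquad c_0(t)=\frac i4\int_{-\epsilon}^ta\chi^2E\,dt'.
\end{equation}

\begin{lemma}\label{asym}
If $x\ne\gamma(t)$ for all $t\ge-\epsilon$, then $u_\lambda(x)\to0$. If $x=\gamma(T)$ with $T>0$, then
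\[
u_\lambda(x)\sim\sum_k\lambda^{-k}\fu_k(x),\qquad v_\lambda(x)\sim\sum_k\lambda^{-1-k}\fv_k(x).
\]
\end{lemma}

\begin{proof}
Choose $x'\in I^+(x)$ and $T'>0$ with $\gamma(T')\notin J^-(x')$. Sum the series \eqref{series} asymptotically. Cut them off to a thin tube around $\gamma$, and again near $\gamma(T')$. Call the results $u^\flat,v^\flat$.

A function vanishing to infinite order on $\gamma$, multiplied by $e^{i\lambda\varphi}$, is $O(\lambda^{-\infty})$ with all derivatives. Thus each of $Pu^\flat-f_\lambda$ and $Pv^\flat+a(u^\flat)^2$ is the sum of a term that is $O(\lambda^{-\infty})$ in $C^\infty$ and a term supported outside $J^-(x')$. All these functions are supported in a fixed compact set $K$.

The properties of $G$ give $u_\lambda-u^\flat=O(\lambda^{-\infty})$, with derivatives, locally in $I^-(x')$. It follows that $P(v_\lambda-v^\flat)=O(\lambda^{-\infty})$ there too. The value $(v_\lambda-v^\flat)(x)$ depends only on this function near the compact set $J^+(K)\cap J^-(x)\subset I^-(x')$. So it is also $O(\lambda^{-\infty})$.
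\end{proof}

\begin{lemma}\label{data}
Assume that the two equations agree on $U$ and have the same responses. Let $\gamma_j$ be the null geodesics with the same future-directed initial vector over $U$, equipped with the same initial screen frame. If $\gamma_1(T_1)\in V$ with $T_1>0$, then $\gamma_1(T_1)=\gamma_2(T_2)$ for a unique $T_2>0$. For all $H\in\Sg$,
\begin{equation}\label{ident}
E_1(T_1,H)=E_2(T_2,H),\qquad\int_0^{T_1}a_1E_1\,dt=\int_0^{T_2}a_2E_2\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Use the same source $f_\lambda$ in both manifolds, and let $x=\gamma_1(T_1)$. The linear responses at $x$ tend to $E_1(T_1,H)\ne0$. By Lemma \ref{asym}, $x=\gamma_2(T_2)$ for some $T_2\ge-\epsilon$. The rays are injective and coincide on $[-\epsilon,0]$, so $T_2$ is unique and positive. Now compare the leading terms \eqref{lead} of both responses. The contributions of $[-\epsilon,0]$ to $c_0$ are equal and cancel.
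\end{proof}

\subsection{Inversion of the Jacobi weighted ray transform}

In this subsection $d\ge1$ is arbitrary.

\begin{theorem}\label{jacobi}
Let $\Phi_j$, $j=1,2$, be Jacobi frames on $[0,T_j]$ such that $t\mapsto L_j(t)$ is injective.
\begin{enumerate}
\item[(a)] If $w\in C([0,T_1];\C)$ and $\mathscr J_1w=0$, then $w=0$.
\item[(b)] Let $w_j$ be smooth and positive, with $\mathscr J_1w_1=\mathscr J_2w_2$. Put $S_j(t)=\int_0^tw_j|m_j(\cdot,iI)|$. Then $S_1(T_1)=S_2(T_2)$, and $\sigma=S_2^{-1}\circ S_1$ satisfies, for all $t$ and $H$,
\begin{equation}\label{match}
L_1(t)=L_2(\sigma(t)),\qquad w_1(t)m_1(t,H)=\dot\sigma(t)\,w_2(\sigma(t))\,m_2(\sigma(t),H).
\end{equation}
\end{enumerate}
\end{theorem}

Normal Jacobi fields along a geodesic in a Riemannian manifold of dimension $d+1$ also satisfy \eqref{jac}. Thus (a) extends \cite[Proposition 3]{FO1} to every dimension, and to geodesics with conjugate points of multiplicity less than $d$.

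The main step is to separate the contribution of small $t$ from the rest of the integral. As in the microlocal Holmgren theorem \cite[Theorem 8.5.6]{Hor} and in \cite{DKSU}, we combine one-sided support with analytic continuation. Localization by an imaginary part, which corresponds to the last step below, appears already in \cite{FO1}.

\begin{lemma}\label{local}
Let $\Phi_1,\Phi_2$ be Jacobi frames with $B_j(t)\ne0$ for all $t>0$. Let $w_j$ be continuous and complex valued, with $\mathscr J_1w_1=\mathscr J_2w_2$. For small $\epsilon>0$ and a unit vector $\omega\in\R^d$, let $\nu_{j,\omega}$ be the image of the measure $w_j(\det A_j)^{-1/2}dt$ on $[0,\epsilon]$ under the increasing function $t\mapsto\omega^TQ_j(t)\omega$. Then there are $\delta>0$ and a nonempty open set $\mathcal O$ of unit vectors such that
\[
\nu_{1,\omega}=\nu_{2,\omega}\ \text{ on }[0,\delta],\qquad\omega\in\mathcal O .
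\]
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(ii) and the hypothesis, the nonzero kernels $\ker B_j(t)$, $t>0$, are finitely many proper subspaces. Choose $\mathcal O$ with closure disjoint from them. All constants below are uniform for $\omega\in\overline{\mathcal O}$.

For $\Im z>0$ and $\Im\zeta>0$, set
\[
H=-z^{-1}\omega\omega^T+\zeta(I-\omega\omega^T)\in\Sg,\qquad
\Delta_j(t,z,\zeta)=-z\det Y_j(t,H).
\]
Then $\Delta_j$ is a polynomial in $(z,\zeta)$. It is the determinant of the map
\begin{equation}\label{map}
c_1\omega+c'\longmapsto c_1(B_j-zA_j)\omega+(A_j+\zeta B_j)c',\qquad c'\perp\omega .
\end{equation}
Put $\Delta_j^{-1/2}=(-z)^{-1/2}m_j$, with the principal root of $-z$. The hypothesis reads $F+F^{\rm far}=0$, where
\[
F=\sum_j(-1)^j\int_0^\epsilon w_j\Delta_j^{-1/2}dt,\qquad
F^{\rm far}=\sum_j(-1)^j\int_\epsilon^{T_j}w_j\Delta_j^{-1/2}dt .
\]

\emph{The near part.} In the splitting $\R\omega\oplus\omega^\perp$, write $Q_j=\left(\begin{smallmatrix}\mu_j&p_j^T\\p_j&Q_j^\perp\end{smallmatrix}\right)$. The Schur complement formula gives
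\[
\Delta_j=\det A_j\cdot\det(I+\zeta Q_j^\perp)\cdot(\kappa_j-z),\qquad
\kappa_j=\mu_j-\zeta p_j^T(I+\zeta Q_j^\perp)^{-1}p_j .
\]
We have $\mu_j\ge ct$ and $Q_j=O(t)$. So, for small $\epsilon$, we have $\|Q_j\|\le1/2$ and $\Re\kappa_j\ge0$ whenever $0\le t\le\epsilon$ and $|\zeta|\le1$. Take the square root of each factor by continuity from $t=0$. This defines $F$ as a holomorphic function with
\begin{equation}\label{near}
|F(z,\zeta)|\le C|\Re z|^{-1/2},\qquad \Re z<0,\quad|\zeta|<1 .
\end{equation}
It agrees with the original $F$ where also $\Im z>0$ and $\Im\zeta>0$. At $\zeta=0$,
\begin{equation}\label{abel}
F(z,0)=\int_0^\infty(s-z)^{-1/2}\,d\nu(s),\qquad\nu=\nu_{2,\omega}-\nu_{1,\omega}.
\end{equation}
The measure $\nu$ has compact support and bounded density.

\emph{The far part.} Let $z=0$, $\Im\zeta>0$ and $t\ge\epsilon$. If \eqref{map} annihilates $c_1\omega+c'$, then $(c',c_1\omega+\zeta c')\in L_j(t)\otimes\C$. By \eqref{iso}, $c'=0$. Then $c_1B_j(t)\omega=0$, so $c_1=0$. Hence $\Delta_j(t,0,\zeta)\ne0$.

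Let $D=\{|\zeta-i/2|<1/4\}$. By compactness there is $r>0$ such that $\Delta_j$ has no zeros on the convex set $[\epsilon,T_j]\times\{|z|<r\}\times D$. Our branch of the square root extends to this set, so $F^{\rm far}$ is holomorphic on $\{|z|<r\}\times D$. By the identity theorem, $F=-F^{\rm far}$ on the part where $\Re z<0$. Thus $F$ extends holomorphically to $(\{\Re z<0\}\cup\{|z|<r\})\times D$. For some $r'>0$, this set contains $\{|z+1|\le1+r'\}\times D$.

\emph{Continuation to $\zeta=0$.} Write $F=\sum_kF_k(\zeta)(z+1)^k$, where the $F_k$ are holomorphic in the unit disc. Cauchy's estimates on the circles $|z+1|=k/(k+1)$ and $|z+1|=1+r'$ give, for $k\ge1$,
\[
|F_k(\zeta)|\le C\sqrt{k+1}\quad(|\zeta|<1),\qquad
|F_k(\zeta)|\le C(1+r')^{-k}\quad(|\zeta-i/2|\le1/8).
\]
The first bound uses \eqref{near}. Apply the maximum principle to $\log|F_k|$ in the region between these two discs. If $\theta>0$ is the harmonic measure of the inner circle at $0$, we get
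\[
|F_k(0)|\le C\sqrt{k+1}\,(1+r')^{-\theta k}.
\]
So $F(\cdot,0)$ is holomorphic in $|z+1|<1+\delta$, where $\delta=(1+r')^\theta-1$.

The integral \eqref{abel} is holomorphic off $[0,\infty)$, and we have shown that it has no jump across $(0,\delta)$. Its jump at $x$ is $2i\int_0^x(x-s)^{-1/2}d\nu(s)$, which therefore vanishes. Convolving once more with $x_+^{-1/2}$ gives $\nu([0,x])=0$ for $0<x<\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jacobi}]
(a) If $w\ne0$, restart $\Phi_1$ at $t_1=\min\supp w<T_1$. By \eqref{restart}, the transform of $w(t_1+\cdot)$ for the restarted frame vanishes. Apply Lemma \ref{local} with two copies of this frame and second function $0$. It shows that $w$ vanishes to the right of $t_1$, a contradiction.

(b) Use $s=S_j(t)$ as a parameter. Then
\[
w_jm_j\,dt=k_j(s,H)\,ds,\qquad k_j=m_j(t,H)/|m_j(t,iI)| .
\]
Both $k_j$ equal $1$ at $s=0$. Let $s_*\le\min_jS_j(T_j)$ be maximal such that $k_1=k_2$ on $[0,s_*]\times\Sg$, and put $t_j=S_j^{-1}(s_*)$. Then $m_2(t_2,\cdot)=c\,m_1(t_1,\cdot)$ for some $c>0$. By Lemma \ref{basic}(iii), $L_1(t_1)=L_2(t_2)$.

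Suppose $t_j<T_j$ for both $j$. Cancel the integrals over $[0,t_j]$, restart the frames, and divide by $m_1(t_1,H)$. By \eqref{restart}, the functions
\[
\hat w_1(t)=w_1(t_1+t),\qquad\hat w_2(t)=c\,w_2(t_2+t)
\]
have equal transforms for the restarted frames. On each of these frames introduce the parameter $\tau=\int_0^t\hat w_j(\det\hat A_j)^{-1/2}$, which is strictly increasing near $0$.

For small $x$, the number $\nu_{j,\omega}([0,x])$ is the value of $\tau$ at which $\omega^T\hat Q_j\omega=x$. So Lemma \ref{local} says that $\omega^T\hat Q_1\omega$ and $\omega^T\hat Q_2\omega$ are the same function of $\tau$, on an interval independent of $\omega\in\mathcal O$. A quadratic form is determined by its values on an open set of unit vectors. Hence $\hat Q_1=\hat Q_2$ as functions of $\tau$ near $0$. It follows that the one-form
\[
w_jm_j\,dt=m_1(t_1,H)\det(I+\hat Q_j\hat H)^{-1/2}\,d\tau
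\]
is independent of $j$ for small $\tau$. Taking its modulus at $H=iI$ shows that $s$ is the same function of $\tau$ for both $j$. So $k_1=k_2$ beyond $s_*$, a contradiction.

Thus, say, $t_1=T_1$. Then $\int_{t_2}^{T_2}w_2m_2\,dt=0$ for all $H$. Restarting and using (a) gives $t_2=T_2$. We have proved $S_1(T_1)=S_2(T_2)$ and $k_1=k_2$. Together with Lemma \ref{basic}(iii), this gives \eqref{match}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Lemma \ref{data} gives the first assertion. Let $\gamma_j$ be parametrized by $[0,T_j]$, with common initial vector $\xi_0$.

\medskip\noindent\emph{Step 1: matching nearby rays.}
Take a spacelike hypersurface $\Sigma\subset U$ through $x_-$. Let $\mathcal N$ be a small neighborhood of $\xi_0$ in the manifold of null vectors over $\Sigma$ with the same normal component as $\xi_0$. For $\xi\in\mathcal N$, let $t\mapsto\Gamma_j(\xi,t)$ be the geodesic in $M_j$ with initial vector $\xi$. Choose initial screen frames smoothly in $\xi$, the same for both $j$. We shrink $\mathcal N$ as needed.

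For $(\xi,t)$ near $(\xi_0,T_1)$, Lemma \ref{data} gives $\Gamma_1(\xi,t)=\Gamma_2(\xi,\tau(\xi,t))\in V$. The function $\tau$ is continuous. To see this, choose $x'\in I^+(x_+)$ in $M_2$ and $T'$ with $\Gamma_2(\xi_0,T')\notin J^-(x')$. Then $0<\tau<T'$ near $(\xi_0,T_1)$, and continuity follows from the injectivity of the rays.

Having no perfect focus is an open condition on a segment, because nearby points are never conjugate. It also passes to subsegments. So (F) gives $\delta>0$ such that, for each $j$, the $\xi\in\mathcal N$ for which $\Gamma_j(\xi,[0,T_j+\delta])$ has no perfect focus form an open dense set. Call $\xi$ \emph{good} if it lies in both sets. Good vectors are dense.

The functions $a_1,a_2$ have the same constant sign along these rays. By \eqref{ident}, Theorem \ref{jacobi}(b) applies for good $\xi$ and $t$ near $T_1$, on the intervals $[0,t]$ and $[0,\tau(\xi,t)]$, with
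\[
w_j=|a_j|\exp\Big(-\frac12\int_0^{\,\cdot}b_j(\partial_t\Gamma_j)\Big).
\]
The functions $S_j(\xi,t)$ are smooth and $\partial_tS_j>0$. By continuity, $S_1(\xi,t)=S_2(\xi,\tau(\xi,t))$ for all $(\xi,t)$ near $(\xi_0,T_1)$. Hence
\[
\sigma(\xi,t)=S_2(\xi,\cdot)^{-1}\big(S_1(\xi,t)\big)
\]
is smooth near $\{\xi_0\}\times[0,T_1]$. It equals $t$ near $t=0$, where the equations agree, and it equals $\tau$ near $t=T_1$. By continuity again, \eqref{match} gives for all $\xi\in\mathcal N$
\begin{equation}\label{match2}
L_1(\xi,t)=L_2(\xi,\sigma),\qquad (a_1E_1)(\xi,t,H)=\partial_t\sigma\cdot(a_2E_2)(\xi,\sigma,H).
\end{equation}

\medskip\noindent\emph{Step 2: the conformal map.}
We identify a point with the family of light rays through it, as in \cite{Low,BIL}. The argument is related to Warner's study of conjugate points of multiplicity at least two \cite{War}.

Put $\tilde\Gamma(\xi,t)=\Gamma_2(\xi,\sigma(\xi,t))$. Since $\mathcal N$ is transversal to the geodesic flow, the maps
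\begin{equation}\label{lifts}
(\xi,t)\mapsto(\Gamma_1,\R\,\partial_t\Gamma_1),\qquad(\xi,t)\mapsto(\tilde\Gamma,\R\,\partial_t\tilde\Gamma)
\end{equation}
are local diffeomorphisms into the bundles of null directions. In particular, $\Gamma_1$ and $\tilde\Gamma$ are submersions with $d$-dimensional fibers. We claim that $\ker d\Gamma_1=\ker d\tilde\Gamma$.

Let $(\eta,\dot t)\in\ker d\Gamma_1$ at $(\xi,t)$, and consider the Jacobi fields $\partial_\eta\Gamma_j$. They have the same initial data. Their scalar products with $\partial_t\Gamma_j$ are constant, as they come from variations through null geodesics. The first field is tangent to its ray at $t$. So both fields are orthogonal to their rays, and their screen initial data lie in $L_1(\xi,t)$. By \eqref{match2}, the second field is tangent to its ray at $\sigma$. Therefore
\[
d\tilde\Gamma(\eta,\dot t)\in\R\,\partial_t\tilde\Gamma .
\]
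Thus the restriction of $\tilde\Gamma$ to a fiber of $\Gamma_1$ has rank at most one.

Suppose this rank is one on an open part of the fiber. By the constant rank theorem the image is locally a curve, and $\R\,\partial_t\tilde\Gamma$ is its tangent line. Then the second map in \eqref{lifts}, restricted to this part of the fiber, factors through the curve and has rank at most one. But its rank is $d\ge2$. So $\tilde\Gamma$ is locally constant on the fibers, and the claim follows by counting dimensions.

Near each $(\xi_0,t)$ we now have $\tilde\Gamma=\Psi\circ\Gamma_1$ for a local diffeomorphism $\Psi$. Its germ at $\gamma_1(t)$ is unique, since $\Gamma_1$ is open, and the same map serves for nearby $t$. As $\gamma_1$ is a compact embedded arc, these germs come from one map defined near $\gamma_1$. This map is injective on $\gamma_1$, so it is a diffeomorphism of a connected neighborhood $W_1$ onto a neighborhood $W_2$ of $\gamma_2$. By Step 1, it is the identity near $x_\pm$.

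At each point near $\gamma_1$, the vectors $\partial_t\Gamma_1$ fill an open set of null directions, and $d\Psi$ maps them to null vectors. A quadratic form vanishing on an open part of the light cone is a multiple of the metric. After shrinking $W_1$, we get $\Psi^*g_2=c\,g_1$. The function $c$ has no zeros and equals one near $x_-$, so it is positive. The transformation law for affine parameters of null geodesics gives $\partial_t\sigma=c\circ\Gamma_1$.

\medskip\noindent\emph{Step 3: the first order term.}
Define positive functions $\alpha,\beta$ by $\alpha\beta=c^{-1}$ and $\alpha\beta^2=\Psi^*a_2/a_1$. Both equal one near $x_-$. Then
\[
\tilde P:=\alpha^{-1}\circ\Psi^*P_2\circ\beta^{-1}=\Box_{g_1}+\tilde b(\nabla\,\cdot\,)+\tilde q .
\]
It remains to prove that $\tilde P=P_1$ near $\gamma_1$, and that $\beta=1$ near $x_+$.

Fix $\xi\in\mathcal N$ and a source $f_\lambda$ as above, supported close to the base point of $\xi$. Pull the series \eqref{series} for the second equation back by $\Psi$, and multiply them by $\beta$. They become formal solutions of $\tilde Pu=f_\lambda$ and $\tilde Pv=-a_1u^2$. The pulled back phase is a Gaussian phase for $g_1$, equal to the original one near the source, so it has the same Taylor series along the ray. Hence the new amplitudes $\tilde\fu_k,\tilde\fv_k$ solve \eqref{hier} for $(\tilde P,a_1)$ with this phase. In particular
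\[
\beta E_2(\xi,\sigma,H)=\tilde E(\xi,t,H):=m_1\exp\Big(-\frac12\int_0^t\tilde b(\partial_t\Gamma_1)\Big).
\]
The second identity in \eqref{match2} becomes
\[
a_1E_1=(\alpha\beta)^{-1}\cdot\alpha\beta^2a_1\cdot\beta^{-1}\tilde E=a_1\tilde E .
\]
Taking logarithmic derivatives in $t$ gives $(\tilde b-b_1)(\partial_t\Gamma_1)=0$. An open set of null directions spans the tangent space, so $\tilde b=b_1$. Finally, the first identity in \eqref{ident} and $\beta E_2=E_1$ give $\beta=1$ near $x_+$.

\medskip\noindent\emph{Step 4: the zeroth order term.}
We now have $\tilde P=P_1+r$, where the function $r$ vanishes near $x_-$. Fix $T$ slightly larger than $T_1$ and a good $\xi$. Write $\gamma=\Gamma_1(\xi,\cdot)$, $E=E_1$ and $\rho(t)=\int_0^tr(\gamma)$. Let $\fu_k,\fv_k$ be the amplitudes for the first equation.

Since $\Psi$ is the identity and $\beta=1$ near $\gamma(T)$, Lemma \ref{asym} and the equality of the responses give
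\begin{equation}\label{second}
\tilde\fu_1=\fu_1,\qquad\tilde\fv_1=\fv_1\qquad\text{at }\gamma(T).
\end{equation}
The two transport operators coincide. So $\tilde\fu_0=\fu_0$ and $\tilde\fv_0=\fv_0$ to infinite order on $\gamma$. Subtracting the equations \eqref{hier} with $k=1$, and using \eqref{transport}, we find for $t\ge0$
\[
\tilde\fu_1-\fu_1=\tfrac i2\rho E,\qquad\tilde\fv_1-\fv_1=Ee,\qquad
4i\dot e=-\dot\rho\,c_0-ia_1\rho E,\quad e(0)=0 .
\]
The first identity in \eqref{second} gives $\rho(T)=0$. Integrating by parts and using $\dot c_0=\frac i4a_1E$, we obtain
\[
0=e(T)=-\frac3{16}\int_0^Ta_1\rho\,E(t,H)\,dt,\qquad H\in\Sg .
\]
Theorem \ref{jacobi}(a) implies $\rho=0$ on $[0,T]$. So $r$ vanishes along every good ray, and by density it vanishes near $\gamma_1$. This proves \eqref{gauge}, after shrinking $W_1$ once more. \qed

\subsection{Proof of Corollary \ref{global}}

The sets $D_j$ are open, because the sphere of null directions at a point is compact. We use the following rigidity fact: two conformal local diffeomorphisms on a connected manifold of dimension at least three coincide if they agree on an open set \cite[Chapter I]{Kob}.

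Let $x\in D_1$. Choose a null direction at $x$, and points $x_-\in U$ and $x_+\in V$ before and after $x$ on the corresponding ray. Theorem \ref{main} gives a germ of a conformal map at $x$. If we change only $x_+$, the two maps agree near $x_-$. If we change only $x_-$, they agree near $x_+$. By rigidity, the germ does not depend on these two points. The same map serves for nearby directions, and the sphere of null directions is connected. So the germ does not depend on the direction either.

The same map also serves for points near $x$, so the germs define a local diffeomorphism $\Psi:D_1\to M_2$. Every null geodesic through $\Psi(x)$ corresponds to one through $x$, and hence meets $U$ before $\Psi(x)$ and $V$ after it. Thus $\Psi(D_1)\subset D_2$. Exchanging the two equations gives the inverse map.

If $x\in U$ or $x\in V$, we may take $x$ itself as an endpoint, so $\Psi(x)=x$. The functions $\alpha,\beta$ are determined by $\Psi$, so they are globally defined. \qed

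\section{Genericity and examples}\label{S5}

\subsection{Condition (F) is generic}

Fix a vector field $X$ on $M$. Let $\mathcal G$ be the set of globally hyperbolic metrics for which $X$ is timelike. It is open in the Whitney $C^\infty$ topology \cite{BM}, and hence is a Baire space.

\begin{proposition}\label{generic}
If $n\ge4$, then for a residual set of $g\in\mathcal G$, all null geodesic segments satisfy \textup{(F)}.
\end{proposition}

\begin{proof}
First we show that the perfect foci of a given segment $\gamma:[0,T]\to M$ can be removed by a small perturbation. Take coordinates $(t,r,y^1,\dots,y^d)$ in which $\gamma$ is the $t$-axis and the fields $\partial_{y^k}$ represent the parallel screen frame. For a symmetric matrix function $\Theta(t)$, add $\Theta_{kl}(t)y^ky^l\,dt^2$ to $g$, cut off away from $\gamma$. The metric and its first derivatives on $\gamma$ do not change, and $R$ becomes $R-\Theta$.

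Let $Y_t$ be the matrix solution of the perturbed Jacobi equation with $Y_t(t)=0$ and $\dot Y_t(t)=I$. Near a perfect focus $t<t'$ of the original metric, the matrix
\[
Z(\Theta,t,t')=Y_t(t')\dot Y_t(t')^{-1}
\]
is defined and symmetric, and it vanishes exactly at perfect foci. By the Wronskian identity, its derivative in $\Theta$ at such a focus is
\[
\Theta\longmapsto-\dot Y_t(t')^{-T}\Big(\int_t^{t'}Y_t^T\Theta Y_t\Big)\dot Y_t(t')^{-1}.
\]
This map is onto the symmetric matrices, since $Y_t$ is invertible just after $t$.

The perfect foci form a compact set of pairs, so a finite-dimensional space of $\Theta$ makes $Z$ a submersion at all of them. For small $\Theta$, the zero set of $Z$ has codimension $d(d+1)/2\ge3$, while $(t,t')$ contributes only two dimensions. By Sard's theorem, almost every small $\Theta$ gives no perfect focus.

Now take a countable dense set of pairs $(\xi,T)$, with $\xi\in TM\setminus\R X$ and $T>0$. For each $g\in\mathcal G$, there is a unique null vector in $\xi+\R X$ with the time orientation of $X$. The set $\mathcal D$ of metrics for which its geodesic exists on $[0,T]$ is open. The subset $\mathcal D'$ on which this segment has no perfect focus is open, and we have shown that it is dense in $\mathcal D$. For a metric in all the open dense sets $\mathcal D'\cup(\mathcal G\setminus\overline{\mathcal D})$, the segments without perfect foci are dense among all segments.
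\end{proof}

\subsection{The linear response is not enough}

We use a plane wave spacetime, whose wave equation is explicitly solvable \cite{Fri}. Let $\phi\in C_c^\infty((-1,1))$ be odd and nonzero. On $M_1=\R^4$, put
\[
g_1=-2\,ds\,dr+e^{-\phi(s)}dy_1^2+e^{\phi(s)}dy_2^2,\qquad
P_1=\Box_{g_1}=-2\partial_s\partial_r+e^{\phi}\partial_{y_1}^2+e^{-\phi}\partial_{y_2}^2 .
\]
Its causal cones lie inside those of the flat metric $-2\,ds\,dr+e^{-\max|\phi|}|dy|^2$, so it is globally hyperbolic. Take the Laplace transform in $r$, with variable $p$, and the Fourier transform in $y$, with variable $\eta$. The formula
\[
\hat u(s)=-\frac1{2p}\int_{-\infty}^s\exp\Big(-\frac{K_+\eta_1^2+K_-\eta_2^2}{2p}\Big)\hat f(s')\,ds',\qquad K_\pm=\int_{s'}^se^{\pm\phi},
\]
is holomorphic for $\Re p>0$, where the exponential has modulus at most one. It defines a solution of $P_1u=f$ on whose support $s$ and $r$ are bounded below. So $u=Gf$.

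For $s'<-1$ and $s>1$ we have $K_+=K_-=s-s'+c$, where $c=\int(\cosh\phi-1)$. Let $M_2$ be Minkowski space, given by $\phi=0$. Take $U=\{s<-1\}$, and identify $V=\{s>1\}\subset M_1$ with $\{s>1+c\}\subset M_2$ by translation. Then $\Lambda_1'=\Lambda_2'$.

Along the $s$-axis, which is a null geodesic, $\operatorname{diag}(e^{-\phi/2},e^{\phi/2})$ solves \eqref{jac}. Thus \eqref{jac} splits into two scalar equations with positive solutions, and there are no conjugate points. The trace-free part of $R$ is $\frac12\ddot\phi\operatorname{diag}(1,-1)$, and it is a component of the Weyl tensor. So $g_1$ is not conformally flat near this ray. With $a_1=a_2=1$, every hypothesis of Theorem \ref{main} holds except $\Lambda_1''=\Lambda_2''$, and the conclusion fails.

\subsection{Condition (F) cannot be dropped}

A focus changes the phase of a beam, so harmonics generated before and after it can cancel. This effect is familiar in nonlinear optics \cite{Boyd}, and on the sphere the cancellation is exact.

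Let $M_1=M_2=\R\times S^3$ with the standard metric, $P=\Box_g-1$ and $a=1$. Put $\iota(t,x)=(t+\pi,-x)$. A spherical harmonic of degree $k$ oscillates with frequency $k+1$, so every solution of $Pu=0$ in $\{t>0\}$ satisfies $u\circ\iota=-u$.

Let $U=\{t<0\}$, $f\in C_c^\infty(U)$, $u=Gf$ and $v=-G(u^2)$. In $\{t>0\}$ the function $u^2$ is invariant under $\iota$. So $v\circ\iota-v$ solves the homogeneous equation and is odd under $\iota$. This means that $v\circ\iota^2=v$. Both $u$ and $v$ are therefore $2\pi$-periodic for $t>0$.

Identify $V=\{1<t<2\}\subset M_1$ with $\{1+2\pi<t<2+2\pi\}\subset M_2$ by translation. Then both responses agree. A ray $\gamma_1$ from $t=-1/2$ to $t=3/2$ has no conjugate points, whereas $\gamma_2$ has perfect foci. Conformal maps preserve conjugate points along null geodesics, so no $\Psi$ exists. Thus (F) cannot be omitted even for one of the two manifolds.

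\section{Conclusion}\label{S6}

We have shown that the linear and quadratic responses determine the metric, the lower order terms and the coefficient of nonlinearity, up to gauge, near the light rays from the sources to the receivers. For generic metrics this holds through arbitrary caustics, and two is the smallest order of linearization for which it is true. The information comes from the dependence of the second harmonic on the shape of the beam, which encodes the Jacobi fields of the ray.

The result has limits. It does not cover $n=3$, where the rank argument of Step 2 fails, or rays on which $a$ vanishes. It gives no information at points that lie on no ray from $U$ to $V$, and we have not proved a stability estimate.

\end{document}
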